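# A closed formula for the global coefficients of Arthur's trace formula for GL(n) and its inner forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the contribution of every nilpotent orbit to the trace formula for $GL(n)$ and its inner forms over a number field, for an arbitrary test function. We deduce a closed formula for all of Arthur's global coefficients, as a sum over hypertrees of products of logarithmic derivatives of the partial Dedekind zeta function. As a consequence, we obtain a bound conjectured by Matz.

**Contents.** 1. Introduction. 2. Notation and preliminaries. 3. Truncation along inducing parabolic subgroups. 4. Canonical subspaces. 5. Nilpotent zeta integrals. 6. Contribution of an arbitrary nilpotent orbit. 7. Computation of Arthur's global coefficients. 8. A result on volumes and cumulants.

## 1. Introduction

**1.1.** — Arthur expanded the geometric side of the trace formula in semi-local weighted orbital integrals [A3, A4]. He evaluated the coefficients $a^L(S,\gamma)$ for semisimple $\gamma$ and reduced the others to the unipotent case.

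For $GL(n)$, apart from computations in low rank (see [Fl], [HW], [WCZP]), two families of unipotent orbits have been treated, both by Chaudouard. The first consists of the orbits whose Jordan blocks all have the same size [C1]. The second consists of those in which every size up to the largest occurs; there the coefficients are given by integrals [C2]. In [C3] he reaches all orbits, but only for "almost invariant" test functions of small support. The answer is then a limit involving truncated integrals of Eisenstein series, which are left unevaluated.

Here we treat all orbits, all test functions and all inner forms, and we evaluate the coefficients. As in [C1], we work on the Lie algebra.

**1.2. A truncation adapted to the orbit.** — Let $G$ be a connected reductive group over a number field $F$, and let $\mathfrak o$ be an adjoint orbit. Its contribution $J^T_{\mathfrak o}(f)$ is a polynomial in the truncation parameter $T$. It is asymptotic to an orbital integral cut off along all parabolic subgroups ([C1]; see [FL] for the group case).

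Our first step, Theorem 3.1.1, shows that for each $X\in\mathfrak o(F)$ it suffices to cut off along the parabolic subgroups from which $X$ is induced. This is in the spirit of [H] and [C2].

**1.3. General linear groups.** — Let $D$ be a central division algebra of degree $d$ over $F$, and let $G=GL_m(D)$. Every nilpotent orbit $\mathfrak o$ is induced from the zero orbit of a Levi subgroup
$$M=GL_{m_1}(D)\times\dots\times GL_{m_r}(D),\qquad m_1\ge\dots\ge m_r.$$
Put $n_i=dm_i$ and $I=\{1,\dots,r\}$. Let $W$ be the group of permutations of $I$ that preserve the $m_i$.

To a Schwartz–Bruhat function $f$ we attach a zeta integral in several variables. After multiplication by explicit linear forms it becomes a function $R_f$, holomorphic near $0$.

**Theorem 1.3.1** (see Theorem 6.1.1). — *For every $\mathfrak o$ and every $f$,*
$$J^{T=0}_{\mathfrak o}(f)=\frac{\operatorname{vol}([M]^1)}{|W|}\ \lim_{\lambda\to0}\sum_{P\in\mathcal P(M)}R_f(\xi_P(\lambda))\,\theta_P(\lambda)^{-1},$$
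*where the $\xi_P$ are explicit linear maps.*

Let $S$ be a finite set of places containing the archimedean places and those where $D$ ramifies. Let $\zeta^S$ be the Dedekind zeta function of $F$ without its factors in $S$. For $p\ge1$ put
$$\beta_p^S(j)=\frac{d^p}{ds^p}\log\zeta^S(s)\Big|_{s=j}\quad(j\ge2),\qquad \beta^S_p(1)=\frac{d^p}{ds^p}\log\big((s-1)\zeta^S(s)\big)\Big|_{s=1}.$$
For $B\subset I$ with $|B|\ge2$, let $n_B^+$ and $n_B^-$ be the largest and smallest of the $n_i$ with $i\in B$. Put
$$w^S_B=\sum_{j=n_B^+-n_B^-+1}^{n_B^+}\beta^S_{|B|-1}(j).$$
A *hypertree* on $I$ is a set $\mathcal H$ of subsets of $I$, each of size at least $2$, which connects $I$ and satisfies $\sum_{B\in\mathcal H}(|B|-1)=r-1$.

**Theorem 1.3.2** (see Theorem 7.2.1, and §4.2 for the measures). — *For every nilpotent orbit $\mathfrak o$,*
$$a^G(S,\mathfrak o)=\frac{\operatorname{vol}([M]^1)}{|W|}\sum_{\mathcal H}\ \prod_{B\in\mathcal H}w_B^S,$$
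*where $\mathcal H$ runs over the hypertrees on $I$.*

For $D=F$, the first values are as follows.

| $(n_1,\dots,n_r)$ | $a^G(S,\mathfrak o)/\operatorname{vol}([M]^1)$ |
|---|---|
| $(1,1)$ | $\frac12\beta_1^S(1)$ |
| $(2,1)$ | $\beta_1^S(2)$ |
| $(1,1,1)$ | $\frac16\big(3\beta_1^S(1)^2+\beta^S_2(1)\big)$ |
| $(2,1,1)$ | $\frac12\big(\beta_1^S(2)^2+2\beta^S_1(2)\beta^S_1(1)+\beta^S_2(2)\big)$ |

By Jordan descent, the theorem determines the coefficients of all conjugacy classes (§7.3). It also gives the bound for $a^G(S,\mathfrak o)/\operatorname{vol}([M]^1)$ conjectured by Matz [M], with a sharper dependence on $S$ (Corollary 7.4.1).

For groups of other types we prove only Theorem 3.1.1. Other zeta functions occur there, already for the symplectic group of rank two [HW].

**1.4. Sources of the method.** — The estimate of Section 3 adapts arguments of [C1, §3] and [FL]. The canonical subspaces and the local weights come from [C2]. For inner forms, see also [L1], [L2].

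The expectation that logarithms of hook products govern the answer comes from the counting of Higgs bundles. See [CL] and the conjecture that ends [C3]. Section 8 imitates the Harder–Narasimhan recursion used in [Sch] and [C3]. The smallness of cumulants of hook products appears in [DF].

**1.5. Plan of the article.** — Section 2 collects the results that we quote, and Section 3 treats an arbitrary reductive group. From Section 4 on, $G=GL_m(D)$. Sections 4 and 5 construct the zeta integrals, and Section 6 uses them to compute $J^T_{\mathfrak o}$. Section 7 extracts the coefficients, with the help of a combinatorial result proved in Section 8.

## 2. Notation and preliminaries

**2.1.** — Let $\mathbb A$ be the adèle ring of $F$, and let $G$ be a connected reductive group over $F$. We use Arthur's notation as in [C1, §2], in particular $P_0$, $\mathfrak a_0$, $\Delta_0$, $\varpi_\alpha$, $\rho_0$, $H_0$, $\tau_P$, $K$ and $[G]^1=G(F)\backslash G(\mathbb A)^1$. Lie algebras are denoted by gothic letters, and $g^{-1}Xg$ stands for $\operatorname{Ad}(g^{-1})X$.

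The group $K$ and the quotients $N_P(F)\backslash N_P(\mathbb A)$ and $\mathfrak n_P(F)\backslash\mathfrak n_P(\mathbb A)$ have volume $1$. The other measures are compatible with the Iwasawa decomposition. For $f\in\mathcal S(\mathfrak g(\mathbb A))$ and $Y\in\mathfrak m_Q(\mathbb A)$, put
$$f_Q(Y)=\int_K\int_{\mathfrak n_Q(\mathbb A)}f(k^{-1}(Y+U)k)\,dU\,dk .$$

We shall use that a compact set of Schwartz–Bruhat functions is dominated by a product of nonnegative Schwartz–Bruhat functions of the coordinates [We, Lemme 5].

**2.2. Induced orbits** (see [C1, §2.9]). — Let $Q=LN$ be a parabolic subgroup and $Y\in\mathfrak l$. The orbit $\operatorname{Ind}_Q^G(Y)$ is the one that meets $\operatorname{Ad}(L)Y+\mathfrak n$ in a dense open set. Induction is transitive.

We call $X\in\mathfrak g$ *$Q$-generic* if $X=Y+U$ with $Y\in\mathfrak l$, $U\in\mathfrak n$ and $X\in\operatorname{Ind}^G_Q(Y)$. The last condition is equivalent to $[\mathfrak q,X]=[\mathfrak l,Y]\oplus\mathfrak n$. Taking a minor of $\operatorname{ad}X$ gives the following fact.

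(2.2.1) For $Y\in\mathfrak l(F)$, the $U\in\mathfrak n(F)$ such that $Y+U$ is not $Q$-generic are zeros of a nonzero polynomial of degree at most $\dim\mathfrak g$.

**2.3. Reduction theory.** — For $T\in\mathfrak a_0^G$ put $\underline T=\min_{\alpha\in\Delta_0}\alpha(T)$, and suppose that $\underline T$ is large. Arthur's functions $F^P(\cdot,T)$ satisfy
$$\sum_{P\supset P_0}\ \sum_{\gamma\in P(F)\backslash G(F)}F^P(\gamma g,T)\,\tau_P(H_0(\gamma g)-T)=1\tag{2.3.1}$$
by [A1, Lemma 6.4]. Moreover, $F^G(g,T)=1$ if and only if $\varpi_\alpha(H_0(\gamma g)-T)\le0$ for all $\alpha\in\Delta_0$ and all $\gamma\in G(F)$. See [A3, Lemma 2.1] and [LW, §3.6].

**2.4. The distributions $J_{\mathfrak o}^T$.** — We use two results of [C1, §§3.2–3.3].

First, $J^T_{\mathfrak o}(f)$ is a polynomial in $T$, and
$$J_{\mathfrak o}^T(f)-\int_{[G]^1}F^G(g,T)\sum_{X\in\mathfrak o(F)}f(g^{-1}Xg)\,dg\longrightarrow0\tag{2.4.1}$$
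as $T\to\infty$ along any ray in the open positive chamber.

Second, writing $J_{\mathfrak o}=J^0_{\mathfrak o}$, we have
$$J^T_{\mathfrak o}(f)=\sum_{Q\supset P_0}p_Q(T)\sum_{\operatorname{Ind}_Q^G\mathfrak o'=\mathfrak o}J^{M_Q}_{\mathfrak o'}(f_Q).\tag{2.4.2}$$
Here $p_Q(T)=\int_{\mathfrak a_Q^G}\Gamma'_Q(H,T)\,dH$ is Arthur's homogeneous polynomial of degree $\dim\mathfrak a_Q^G$ [A2, §2].

## 3. Truncation along inducing parabolic subgroups

**3.1. The statement.** — For $\alpha\in\Delta_0$, let $Q_\alpha$ be the corresponding standard maximal parabolic subgroup. For $X\in\mathfrak g(F)$, put $\chi^T(g,X)=1$ if
$$\varpi_\alpha(H_0(\gamma g)-T)\le0$$
for all $\alpha\in\Delta_0$ and $\gamma\in G(F)$ such that $\gamma X\gamma^{-1}$ is $Q_\alpha$-generic. Put $\chi^T(g,X)=0$ otherwise. By §2.3, we have $\chi^T(g,X)\ge F^G(g,T)$.

**Theorem 3.1.1.** — *Let $f\in\mathcal S(\mathfrak g(\mathbb A))$. There is $c>0$ such that, for $\underline T$ large,*
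$$\int_{[G]^1}\sum_{X\in\mathfrak g(F)}|f(g^{-1}Xg)|\,\big(\chi^T(g,X)-F^G(g,T)\big)\,dg\ll(1+\|T\|)^{\dim\mathfrak a_0}e^{-c\underline T}.$$
*In particular, (2.4.1) remains true with $\chi^T(g,X)$ in place of $F^G(g,T)$.*

**3.2. A counting lemma.** — For $H\in\mathfrak a_0^G$, let $a_H$ be the corresponding element of the split component $A_0^\infty$.

**Lemma 3.2.1.** — *Let $\phi$ vary in a compact subset of $\mathcal S(\mathfrak g(\mathbb A))$. Suppose that the simple roots are bounded below on $H$ by a fixed constant. Then, for $\alpha\in\Delta_0$,*
$$e^{-2\rho_0(H)}\sum_{X\text{ not }Q_\alpha\text{-generic}}|\phi(a_H^{-1}Xa_H)|\ll e^{-\alpha(H)},$$
*where the sum is over elements of $\mathfrak g(F)$.*

**Proof.** — Take coordinates in a basis of weight vectors, and dominate $\phi$ by a product. For a coordinate of weight $\beta$, we have three bounds:

- the sum over $F$ is $\ll\max(1,e^{\beta(H)})$;
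- the sum over $F\setminus\{0\}$ is $\ll e^{\beta(H)}$;
- the sum over a set of bounded cardinality is $\ll1$.

The product of the first bounds over all coordinates is $\ll e^{2\rho_0(H)}$. For each root $\beta$ of $N_{Q_\alpha}$ we have $e^{-\beta(H)}\ll e^{-\alpha(H)}$. It therefore suffices to gain one factor $e^{-\beta(H)}$ with such a $\beta$.

If $X\notin\mathfrak q_\alpha$, some coordinate of weight $-\beta$ is nonzero, and the second bound gives the gain.

If $X=Y+U\in\mathfrak q_\alpha$, fix $Y$ and let $\Phi$ be the polynomial of (2.2.1). Let $j$ be the least index such that substituting the first $j$ coordinates of $U$ makes $\Phi$ identically zero. The $j$-th coordinate then lies in a set of at most $\dim\mathfrak g$ elements, determined by $Y$ and the earlier coordinates. For each $j$, sum over the coordinates in reverse order. The third bound gives the gain. $\square$

**3.3. Proof of Theorem 3.1.1.** — By (2.3.1), the integral is the sum over $P\ne G$ of
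$$\int_{P(F)\backslash G(\mathbb A)^1}F^P(g,T)\,\tau_P(H_0(g)-T)\sum_X\chi^T(g,X)\,|f(g^{-1}Xg)|\,dg.$$
By the definition of $F^P$, we may restrict to $g=pa_Hk$, with $k\in K$ and $p$ in a fixed compact subset of $N_0(\mathbb A)M_0(\mathbb A)^1$. The roots in $\Delta_0^P$ are bounded below on $H$. The projection of $H-T$ to $\mathfrak a_0^P$ is a nonpositive combination of the simple coroots. Hence the projection of $H$ lies in a set of volume $O((1+\|T\|)^{\dim\mathfrak a_0})$.

Let $\alpha\in\Delta_0\setminus\Delta_0^P$. The condition $\tau_P=1$ gives $\varpi_\alpha(H-T)>0$. Since distinct simple roots make obtuse angles, it also gives $\alpha(H)\ge\alpha(T)$. By the first inequality, $\chi^T(g,X)=1$ forces $X$ not to be $Q_\alpha$-generic. By the second, all simple roots are bounded below on $H$, so $a_H^{-1}pa_Hk$ stays in a fixed compact set.

The measure is $e^{-2\rho_0(H)}dp\,dH\,dk$. By Lemma 3.2.1, the integrand against $dp\,dH\,dk$ is $\ll e^{-\alpha(H)}$ for every $\alpha\in\Delta_0\setminus\Delta_0^P$. Take the geometric mean of these bounds and integrate over $\alpha(H)\ge\alpha(T)$. $\square$

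## 4. Canonical subspaces

**4.1. Set functions.** — A *set function* on a finite set $I$ is a real function $\psi$ on the subsets of $I$ with $\psi(\emptyset)=0$. A vector $x\in\mathbb R^I$ defines the *modular* function $x(B)=\sum_{i\in B}x_i$.

For $A\subset I$, we write $\psi|A$ for the restriction to $A$. We write $\psi/A$ for the set function $C\mapsto\psi(A\cup C)-\psi(A)$ on $I\setminus A$. The *edges* of $\psi$ are the numbers
$$e_{A;ab}(\psi)=\psi(A\cup\{a,b\})-\psi(A\cup\{a\})-\psi(A\cup\{b\})+\psi(A)\qquad(a\ne b,\ a,b\notin A).$$
They all vanish if and only if $\psi$ is modular. We call $\psi$ *submodular* if they are all $\le0$. We also put
$$\delta_I(\psi)=\psi(I)-\sum_{i\in I}\psi(\{i\}),\qquad \Pi(\psi)=\{x\in\mathbb R^I: x(B)\le\psi(B)\ \text{for all }B,\ x(I)=\psi(I)\}.$$
We measure $\Pi(\psi)$ with Lebesgue measure in all the coordinates but one.

Let $r=|I|$. For an ordering $\sigma$ of $I$, define $x_\sigma(\psi)\in\mathbb R^I$ by requiring it to agree with $\psi$ on the initial segments of $\sigma$. If $\psi$ is submodular, $\Pi(\psi)$ is the convex hull of these points [E], and they form a positive orthogonal set in Arthur's sense. The volume of $\Pi(\psi)$ is then
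$$\mathcal V_I(\psi)=\lim_{\lambda\to0}\sum_\sigma e^{\langle\lambda,x_\sigma(\psi)\rangle}\theta_\sigma(\lambda)^{-1},\qquad\theta_\sigma(\lambda)=\prod_{j<r}(\lambda_{\sigma(j)}-\lambda_{\sigma(j+1)}).$$
For arbitrary $\psi$, this limit is a homogeneous polynomial of degree $r-1$. It is invariant under addition of modular functions.

**4.2. The group.** — From now on $G=GL_m(D)$, acting on the right $D$-space $V=D^m$, and $n=md$. The subgroup $P_0$ consists of the upper triangular matrices.

Each $D\otimes F_v$ is identified with a matrix algebra over a division algebra, compatibly with a maximal order of $D$ at the finite places. The group $K_v$ is the standard maximal compact subgroup. It contains the permutation matrices.

The set $S$ is always as in §1.3. For $v\notin S$ we have $\mathfrak g(F_v)=\operatorname{Mat}_n(F_v)$, and $\mathbf 1_v$ denotes the characteristic function of $\operatorname{Mat}_n(\mathcal O_v)$. We put $\mathbf 1^S=\bigotimes_{v\notin S}\mathbf 1_v$.

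For a Levi subgroup $L$, we take $\log|\operatorname{Nrd}|$ of its blocks as coordinates on $\mathfrak a_L$, and we use Lebesgue measure. Coroot lattices then have covolume $1$. With another measure on $\mathfrak a_M^G$, the formulas of §1.3 acquire the covolume of the coroot lattice as a factor.

We keep the notation $\mathfrak o$, $M$, $I$, $W$ of §1.3. Orderings $\sigma$ of $I$ correspond to elements of $\mathcal P(M)$, and $P$ denotes the standard one. For $B\subset I$ put $m_B=\sum_{i\in B}m_i$. An index $B$ on an object means that it is formed from $(m_i)_{i\in B}$. For example, $\mathfrak o_B$ is an orbit for $GL_{m_B}(D)$, and $W_B$ is a group of permutations of $B$.

**4.3. The subspaces $V_B$.** — For $1\le c\le m_1$ and $B\subset I$, put $b_c(B)=\#\{i\in B:m_i\ge c\}$. Label the basis of $V$ as $v_{c,l}$, with $1\le l\le b_c(I)$, ordered first by $l$ and then by $c$. Define $X\in\mathfrak o(F)\cap\mathfrak n_P$ by $Xv_{c,l}=v_{c,l-1}$, where $v_{c,0}=0$. Put
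$$V_B=\operatorname{span}\{v_{c,l}:l\le b_c(B)\}.$$
This subspace has rank $m_B$ and depends only on the $W$-orbit of $B$.

Let $A$ and $B$ be disjoint. On $V_{A\cup B}/V_A$, the element $X$ induces the analogous element of $\mathfrak o_B$. Its subspaces are the $V_{A\cup C}/V_A$ with $C\subset B$.

We say that $X$ *lowers* a flag if it maps each member into the preceding one.

**Lemma 4.3.1** (cf. [C2, §2]). —

1. *Let $\sigma$ be an ordering of $I$. The $V_B$, for $B$ an initial segment of $\sigma$, form the only flag lowered by $X$ with successive ranks $m_{\sigma(1)},\dots,m_{\sigma(r)}$. This remains true after extension of $F$.*
2. *The element $X$ is generic for the stabilizer of a subspace $V'\ne0,V$ if and only if $V'$ is one of the $V_B$.*

**Proof.** — Let $P'$ be the stabilizer of a flag as in assertion 1. The centralizer $G_X$ is connected and has dimension $\dim M$. Hence the $P'$-orbit of $X$ is open in $\mathfrak n_{P'}$, and $G_X\subset P'$. Since $\mathfrak n_{P'}$ has only one open orbit, two such flags are conjugate under $G_X$ over an algebraic closure. They are therefore equal.

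Suppose that $X$ is generic for the stabilizer of $V'$. Concatenate the flags of iterated kernels of $X$ on $V'$ and on $V/V'$. By transitivity, $\mathfrak o$ is the Richardson orbit of the resulting flag. Its ranks are thus the $m_i$ in some order, and assertion 1 applies. Conversely, $\mathfrak o_B\times\mathfrak o_{I\setminus B}$ induces $\mathfrak o$. $\square$

**4.4. Degrees.** — Let $\Omega$ be the space of $W$-invariant set functions on $I$. Let $\Omega_0$ be its subspace of modular functions, and put $\overline\Omega=\Omega/\Omega_0$.

For $g\in G(F_v)$ or $g\in G(\mathbb A)$, write $g=qk$ with $q$ stabilizing $V_B$ and $k\in K$. Put
$$\omega_g(B)=\log|\operatorname{Nrd}(q|V_B)|.$$
Then $\omega_g\in\Omega$, and the adelic function is the sum of the local ones.

An element $h$ of $G_X$ stabilizes every $V_B$, so $\omega_{hg}=\omega_h+\omega_g$. The reductive quotient of $G_X$ has one general linear factor for each size of Jordan block. The factor containing the block $c$ occurs in $V_B$ with multiplicity $b_c(B)$, which is additive in $B$. It follows that $h\mapsto\omega_h$ induces an isomorphism $G_X(\mathbb A)/G_X(\mathbb A)^1\simeq\Omega_0$.

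In particular, the class of $\omega_g$ in $\overline\Omega$ depends only on $Y=g^{-1}Xg$. We denote it by $\omega(Y)$. It is invariant under conjugation by $K$.

Let $U$ be a matrix of size $m_a\times m_b$ over $D\otimes F_v$, of full rank, with $m_a\ge m_b$. Write $U=k\binom{U'}{0}$ with $k$ in the maximal compact subgroup, and put $N(U)=|\operatorname{Nrd}U'|$. For $v\notin S$, this is the largest absolute value of a maximal minor of $U$.

**Lemma 4.4.1.** —

1. *Let $I=B_1\sqcup\dots\sqcup B_p$. Let $Y\in\mathfrak o(F_v)$ be block upper triangular, with diagonal blocks $Y_j\in\mathfrak o_{B_j}(F_v)$. Put $A_j=B_1\cup\dots\cup B_{j-1}$. Then $(\omega(Y)/A_j)|B_j=\omega(Y_j)$ modulo modular functions.*
2. *If $r=2$ and $Y=\begin{pmatrix}0&U\\0&0\end{pmatrix}$, then $e_{\emptyset;12}(\omega(Y))=\log N(U)$.*

**Proof.** — The flags of Lemma 4.3.1 for the $Y_j$ concatenate to a flag lowered by $Y$. By uniqueness, the block flag consists of the subspaces attached to $Y$ and the $A_j$. After conjugating $X$ by a permutation matrix, the same holds for $X$. Then $Y=g^{-1}Xg$ with $g$ block upper triangular, and assertion 1 follows from the definition of $\omega_g$.

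For assertion 2, conjugate by $K_v$ and take $g=\operatorname{diag}(1,U')$. $\square$

**4.5. Equal blocks.** — A *class* is an orbit of $W$ in $I$. Let $k$ be the number of classes, and put $I_==\{i<r:m_i=m_{i+1}\}$. Thus $|I_=|=r-k$.

If $i\in I_=$ is the $p$-th element of its class $C$, define
$$\varepsilon_i(B)=-\max(0,|B\cap C|-p),\qquad u_i(\omega)=-e_{\{1,\dots,i-1\};\,i,i+1}(\omega).$$
For $\xi\in\overline\Omega^*_{\mathbb C}$ put $\ell_i(\xi)=-\langle\xi,\varepsilon_i\rangle$. The edge $e_{A;ab}(\varepsilon_i)$ is $-1$ if $a,b\in C$ and $|A\cap C|=p-1$, and is $0$ otherwise. Hence $u_i(\varepsilon_{i'})=\delta_{ii'}$.

Call an edge *mixed* if $m_a\neq m_b$. If all the mixed edges of $\omega\in\Omega$ vanish, then $\omega(B)=\sum_C\omega(B\cap C)$, and each term depends only on $|B\cap C|$. In that case
$$\omega\equiv\sum_{i\in I_=}u_i(\omega)\,\varepsilon_i\pmod{\Omega_0}.\tag{4.5.1}$$

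## 5. Nilpotent zeta integrals

**5.1. Semi-local integrals.** — We give $\mathfrak o(F_v)$ the invariant measure
$$\int\phi(Y)\,dY=\int_{K_v}\int_{\mathfrak n_P(F_v)}\phi(k^{-1}Uk)\,dU\,dk.$$
Any other ordering of the blocks gives a proportional measure. For $v\notin S$, we give $\mathfrak n_P(\mathcal O_v)$ volume $1$. Together with §2.1, this fixes the measure on $\mathfrak o(F_S)$. Put
$$Z_S(f_S,\xi)=\int_{\mathfrak o(F_S)}f_S(Y)\,e^{\langle\xi,\omega(Y)\rangle}\,dY.$$

**Lemma 5.1.1.** — *For $f_S\in\mathcal S(\mathfrak g(F_S))$, this integral is absolutely convergent, holomorphic and bounded on a tube $\|\operatorname{Re}\xi\|<\epsilon_0$.*

**Proof.** — The edges separate the points of $\overline\Omega$. By Hölder's inequality, it suffices to integrate $|f_S|\exp(\epsilon|e_{A;ab}|)$ for one edge and small $\epsilon$. We may also work with one place at a time.

Order the blocks so that $a,b$ come just after $A$, with $m_a\ge m_b$. By Lemma 4.4.1, the edge is $\log N(U_{ab})$, where $U_{ab}$ is a block of $U$. The function $N$ has polynomial growth. It is bounded below by a constant times $|\operatorname{Nrd}|$ of the top square submatrix. Finally, a small negative power of a nonzero polynomial is integrable against Schwartz–Bruhat functions. $\square$

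**5.2. Unramified integrals.** — For $v\notin S$, the measure $\mathbf 1_v\,dY$ is a probability measure, and we write $\mathbf E$ for its expectation. For a $K_v$-invariant function, it is computed by taking $Y=U$ uniform in $\mathfrak n_P(\mathcal O_v)$, with the blocks in any order. Put $Z_v(\xi)=\mathbf E\,e^{\langle\xi,\omega(Y)\rangle}$.

For $A\subset I$, $\xi_1\in\overline\Omega^*_{A,\mathbb C}$ and $\xi_2\in\overline\Omega^*_{I\setminus A,\mathbb C}$, define
$$\langle\xi_1\boxplus\xi_2,\omega\rangle=\langle\xi_1,\omega|A\rangle+\langle\xi_2,\omega/A\rangle.$$
Let $\mu_I$ be the Young diagram with rows $n_1,\dots,n_r$. The box $(j,c)$ has arm $a=n_j-c$ and leg $l=\#\{i>j:n_i\ge c\}$.

**Lemma 5.2.1.** — *On a tube independent of $v$, we have:*

1. $Z_v(\xi_1\boxplus\xi_2)=Z_{v,A}(\xi_1)\,Z_{v,I\setminus A}(\xi_2)$;
2. $\displaystyle Z_v(s\delta_I)=\prod_{\square\in\mu_I}\frac{\zeta_v(1+a+ls)}{\zeta_v(1+a)}$;
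3. $\displaystyle Z_v(\xi)\prod_{i\in I_=}\frac{\zeta_v(1)}{\zeta_v(1+\ell_i(\xi))}=1+O(q_v^{-3/2})$, *uniformly.*

**Proof.** — Over $F_v$, the constructions of Section 4 are those for $GL_n$ with blocks of sizes $n_i$.

*Assertion 1.* Order the blocks with $A$ first. The two diagonal blocks of $U$ are independent and uniform, so Lemma 4.4.1 applies.

*Assertion 2.* Let $y_1,y_2,\dots$ be the columns of a uniform integral matrix with $n'$ rows. Put
$$N_c=\frac{\|y_1\wedge\dots\wedge y_c\|}{\|y_1\wedge\dots\wedge y_{c-1}\|}.$$
Given the earlier columns, $N_c$ is the norm of a uniform vector in $\mathcal O_v^{n'-c+1}$. So the $N_c$ are independent, and
$$\mathbf E\,N_c^x=\frac{\zeta_v(n'-c+1+x)}{\zeta_v(n'-c+1)}.\tag{5.2.1}$$

Write $U=p^{-1}Xp$ with $p\in P(F_v)$, and let $p_i$ be the diagonal blocks of $p$. Then
$$U_{12}U_{23}\cdots U_{i-1,i}=p_1^{-1}\binom{1_{n_i}}{0}p_i.$$
The $n_i$-th exterior power of this matrix has norm $|\det p_i|\,e^{-\omega_p(\{i\})}$. Therefore
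$$e^{\delta_I(\omega(U))}=\prod_{i\ge2}\big\|\Lambda^{n_i}(U_{12}\cdots U_{i-1,i})\big\|.$$

Integrate successively over $U_{12},U_{23},\dots$. At the step $U_{j,j+1}$, the images of the products $U_{j+1,j+2}\cdots U_{i-1,i}$, for $i>j$, form a flag in $F_v^{n_{j+1}}$. By invariance under $GL_{n_{j+1}}(\mathcal O_v)$, we may take this flag to be standard. The factor that depends on $U_{j,j+1}$ is then
$$\prod_{i>j}(N_1\cdots N_{n_i})=\prod_cN_c^{\,l(j,c)}.$$
Formula (5.2.1) gives assertion 2.

*Assertion 3.* By Lemma 4.4.1, an edge $e_{A;ab}$ with $n_a\ge n_b$ has the law of $\log(N_1\cdots N_{n_b})$, with $n'=n_a$. Hence $\mathbf E\exp(|e_{A;ab}|/2)$ is bounded independently of $v$. Moreover, a mixed edge is nonzero with probability $O(q_v^{-2})$.

Apply (4.5.1) where all mixed edges vanish. On the complementary event, apply Hölder's inequality with exponents $4/3$ and $4$. On a small tube, this gives
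$$Z_v(\xi)=\mathbf E\,e^{-\sum_i\ell_i(\xi)u_i}+O(q_v^{-3/2}).$$
The variables $u_i=-\log|\det U_{i,i+1}|$ are independent. By (5.2.1), the main term is
$$\prod_{i\in I_=}\prod_{j=1}^{n_i}\frac{\zeta_v(j+\ell_i(\xi))}{\zeta_v(j)}.$$
The factors with $j\ge2$ are $1+O(q_v^{-3/2})$. $\square$

**5.3. The global integral.** — Put
$$z_0(x)=\frac{x\,\zeta^S(1+x)}{\operatorname{Res}_{s=1}\zeta^S(s)},\qquad z_a(x)=\frac{\zeta^S(1+a+x)}{\zeta^S(1+a)}\quad(a\ge1),\qquad h_B(s)=\prod_{\square\in\mu_B}z_a(ls),$$
and
$$R^S(\xi)=\prod_{i\in I_=}z_0(\ell_i(\xi))\ \prod_{v\notin S}\Big(Z_v(\xi)\prod_{i\in I_=}\frac{\zeta_v(1)}{\zeta_v(1+\ell_i(\xi))}\Big).$$
By Lemma 5.2.1, $R^S$ is holomorphic and of polynomial growth on a tube, and $R^S(0)=1$.

**Proposition 5.3.1.** — *Let $f=f_S\otimes\mathbf 1^S$. The integral*
$$Z(f,\xi)=\int_{G_X(\mathbb A)\backslash G(\mathbb A)}f(g^{-1}Xg)\,e^{\langle\xi,\omega_g\rangle}\,dg$$
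*converges absolutely when $\operatorname{Re}\xi$ is small and all $\operatorname{Re}\ell_i(\xi)>0$. For a normalization of $dg$ independent of $f$ and $S$, we have*
$$R_f(\xi):=Z(f,\xi)\prod_{i\in I_=}\ell_i(\xi)=Z_S(f_S,\xi)\,R^S(\xi).$$
*In particular $R_f(0)=f_P(0)$.*

**Proof.** — The quotient is the restricted product of the $\mathfrak o(F_v)$ with respect to the $K_v$-orbits of $X$.

Let $v\notin S$ and $q=q_v$. By Hensel's lemma, $U\in\mathfrak n_P(\mathcal O_v)$ is $K_v$-conjugate to $X$ if and only if its reduction lies in the open $P$-orbit. So the $K_v$-orbit of $X$ has volume
$$\frac{|M(\mathbb F_q)|}{|G_X(\mathbb F_q)|}=(1-q^{-1})^{r-k}(1+O(q^{-2})).$$
Indeed, the two groups have the same dimension, and their reductive quotients have $r$ and $k$ general linear factors respectively.

Thus $dg$ is proportional to $dY_S\prod_{v\notin S}\zeta_v(1)^{r-k}dY_v$. Lemmas 5.1.1 and 5.2.1 give the convergence, and the identity up to a constant. The condition $R_f(0)=f_P(0)$ fixes this constant independently of $S$. $\square$

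Every $f\in\mathcal S(\mathfrak g(\mathbb A))$ has the above form when $S$ is large enough.

**Lemma 5.3.2.** — *We have $R^S(\xi_1\boxplus\xi_2)=R_A^S(\xi_1)\,R^S_{I\setminus A}(\xi_2)$ and $R^S(s\delta_I)=h_I(s)$.*

**Proof.** — Let $i\in I_=$ be the $p$-th element of its class $C$, and put $p'=|A\cap C|$.

If $p<p'$, then $\varepsilon_i|A$ is the $p$-th generator attached to $C\cap A$; otherwise it is zero. If $p>p'$, then $\varepsilon_i/A$ is the $(p-p')$-th generator attached to $C\setminus A$; otherwise it is modular. So the numbers $\ell_i(\xi_1\boxplus\xi_2)$ are those attached to $\xi_1$, those attached to $\xi_2$, and some zeros. The first identity now follows from Lemma 5.2.1 (1).

Next, $\ell_i(s\delta_I)=s(|C|-p)$. The integers $|C|-p$ are exactly the nonzero legs of the boxes of arm $0$. The second identity follows from Lemma 5.2.1 (2). $\square$

## 6. Contribution of an arbitrary nilpotent orbit

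**6.1. The statement.** — We regard $T\in\mathfrak a_0^G\subset\mathbb R^m$ as an element of $\Omega$, by letting $T(B)$ be the sum of its first $m_B$ coordinates. Its edges are at most $-c\,\underline T$ when $\underline T>0$, for a constant $c>0$.

A polynomial $p$ on $\overline\Omega$ defines a differential operator $p(\partial)$ in $\xi$, with symbol $p$. Finally, we put
$$\langle\xi_\sigma(\lambda),\omega\rangle=-\sum_{i\in I}\lambda_i\big(x_\sigma(\omega)_i-\omega(\{i\})\big).$$

**Theorem 6.1.1.** — *For all $f\in\mathcal S(\mathfrak g(\mathbb A))$ and all $T$,*
$$J_{\mathfrak o}^T(f)=\frac{\operatorname{vol}([M]^1)}{|W|}\,\big[\mathcal V_I(T-\partial)R_f\big](0).$$
*In particular,*
$$J_{\mathfrak o}(f)=\frac{\operatorname{vol}([M]^1)}{|W|}\lim_{\lambda\to0}\sum_\sigma R_f(\xi_\sigma(\lambda))\,\theta_\sigma(\lambda)^{-1}.$$

The cases $k=1$ and $k=r$, for $D=F$, correspond to the results of [C1, §5] and [C2].

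The second formula follows from the first and §4.1. The proof of the first occupies §§6.2–6.5. By linearity we may assume $f\ge0$. The constants $c_1,c_2,c_3>0$ below depend neither on $f$ nor on $T$.

**6.2. Unfolding.** — Let $g\in G(\mathbb A)^1$. By Lemma 4.3.1, $\chi^T(g,X)=1$ if and only if $\omega_g(B)\le T(B)$ for all $B$. For $\psi\in\Omega$ put
$$\varphi(\psi)=\operatorname{vol}\{y\in\Omega_0:y\le\psi,\ y(I)=\psi(I)\},$$
the volume being taken in an affine space of dimension $k-1$. This function descends to $\overline\Omega$.

Let $\nu$ be the image on $\overline\Omega$ of the positive measure $f(g^{-1}Xg)\,dg$ of §5.3. The set $\mathfrak o(F)$ is a single $G(F)$-orbit, and $G_X(F)\backslash G_X(\mathbb A)^1$ has finite volume. Integrating first over $G_X$ and using §4.4, we get
$$\int_{[G]^1}\sum_{X'\in\mathfrak o(F)}\chi^T(g,X')f(g^{-1}X'g)\,dg=c_1\int\varphi(T-\omega)\,d\nu(\omega).\tag{6.2.1}$$
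By Theorem 3.1.1, this is $J_{\mathfrak o}^T(f)+o(1)$ as $T\to\infty$ along a ray in the open chamber.

**6.3. Integration along the cone.** — Let $\Lambda$ be the image on $\overline\Omega$ of Lebesgue measure on $\mathbb R_{\ge0}^{I_=}$ under $u\mapsto\sum u_i\varepsilon_i$. Its Laplace transform is $\prod_i\ell_i(\xi)^{-1}$.

**Lemma 6.3.1.** — *For every $\psi\in\Omega$, we have $\int\varphi(\psi-\omega)\,d\Lambda(\omega)=c_2\operatorname{vol}\Pi(\psi)$.*

**Proof.** — To $y\in\Omega_0$ and $u\in\mathbb R_{\ge0}^{I_=}$ attach $x\in\mathbb R^I$ as follows. On the first element of each class, $x$ agrees with $y$. For $i\in I_=$, put $x_{i+1}=x_i-u_i$. This parametrizes linearly the vectors that decrease on each class, which form a fundamental domain for $W$. Moreover,
$$\Big(y+\sum_iu_i\varepsilon_i\Big)(B)=\max_{w\in W}x(wB).$$
As $\psi$ is $W$-invariant, the conditions in the integral say exactly that $x\in\Pi(\psi)$. The polytope $\Pi(\psi)$ is $W$-stable, and the lemma follows. $\square$

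**6.4. Smoothing.** — Choose a norm on $\overline\Omega$ such that each class $\eta$ has a representative with $\eta(I)=0$ and $\max_B|\eta(B)|\le\|\eta\|$. Let $b$ be a smooth probability density supported in the unit ball, with Laplace transform $\widehat b$. For $0<\epsilon\le1$, let $b_\epsilon$ be its rescaling to the ball of radius $\epsilon$.

The function $R_f(\xi)\widehat b(\epsilon\xi)$ is holomorphic and rapidly decreasing on a tube. Shifting the contour in the inversion formula, we see that it is the Laplace transform of a function $\rho_\epsilon$ with
$$|\rho_\epsilon(\eta)|\ll\epsilon^{-N}e^{-\epsilon_1\|\eta\|},$$
for some fixed $N,\epsilon_1>0$. By Proposition 5.3.1, $\nu*b_\epsilon$ and $\Lambda*\rho_\epsilon$ have the same Laplace transform on a nonempty tube. They are therefore equal.

Let $\iota\in\Omega$ take the value $1$ on every $B\ne\emptyset,I$, with $\iota(I)=0$. Put $\psi_\pm=T\pm\epsilon\iota$. For $\|\eta\|\le\epsilon$, we have
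$$\varphi(\psi_--\omega-\eta)\le\varphi(T-\omega)\le\varphi(\psi_+-\omega-\eta).$$
By Lemma 6.3.1, the integral $\int\varphi(T-\omega)\,d\nu(\omega)$ therefore lies between the two numbers
$$c_2\int\operatorname{vol}\Pi(\psi_\pm-\eta)\,\rho_\epsilon(\eta)\,d\eta.\tag{6.4.1}$$

Take $T=tT_1$ with $T_1$ in the open chamber, and let $t\to\infty$. There is $c>0$ such that $\psi_\pm-\eta$ is submodular for $\|\eta\|\le ct$. On that ball, $\operatorname{vol}\Pi=\mathcal V_I$. Both functions have polynomial growth everywhere. Replacing one by the other in (6.4.1) thus costs $O(\epsilon^{-N}e^{-c't})$, for some $c'>0$. Furthermore,
$$\int\mathcal V_I(\psi_\pm-\eta)\rho_\epsilon(\eta)\,d\eta=\mathcal V_I(\psi_\pm-\partial)\big[R_f(\xi)\widehat b(\epsilon\xi)\big]_{\xi=0}=\big[\mathcal V_I(T-\partial)R_f\big](0)+O(\epsilon t^{r-1}).$$
With $\epsilon=e^{-c't/(2N)}$, both errors tend to $0$.

Two polynomials whose difference tends to $0$ on every ray of an open cone are equal. By (6.2.1), we conclude that
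$$J^T_{\mathfrak o}(f)=c_3\big[\mathcal V_I(T-\partial)R_f\big](0).\tag{6.4.2}$$

**6.5. The constant.** — The part of degree $r-1$ in $T$ of the right side of (6.4.2) is $c_3\mathcal V_I(T)f_P(0)$.

In (2.4.2), the terms of degree $r-1$ are those with $M_Q$ conjugate to $M$ and $\mathfrak o'=0$. Each equals $p_Q(T)\operatorname{vol}([M]^1)f_P(0)$. Here we use the standard fact that the invariant orbital integrals of $f_Q$ depend only on the Levi factor of $Q$.

Each such standard $Q$ corresponds to $|W|$ orderings $\sigma$. By [A2, Corollary 6.4], applied to the orthogonal set $(x_\sigma(T))$, the sum of the $p_Q(T)$ over all orderings is $\mathcal V_I(T)$. Hence $c_3=\operatorname{vol}([M]^1)/|W|$. $\square$

## 7. Computation of Arthur's global coefficients

**7.1. Weighted orbital integrals.** — We pass between $G$ and $\mathfrak g$ by $Y\mapsto1+Y$. By (2.4.1), $J_{\mathfrak o}$ then corresponds to the distribution that Arthur attaches to a unipotent orbit [A3, Theorem 4.2].

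A partition $\pi$ of $I$ determines a Levi subgroup $L_\pi\supset M$ and an orbit $\mathfrak o_\pi=\prod_{B\in\pi}\mathfrak o_B$. Restricting $\psi$ to the unions of blocks gives a set function on $\pi$. We denote its volume polynomial by $\mathcal V_\pi(\psi)$. Arthur's weighted orbital integral is
$$J_{L_\pi}(\mathfrak o_\pi,f_S)=\int_{\mathfrak o(F_S)}f_S(Y)\,\mathcal V_\pi(-\omega(Y))\,dY.\tag{7.1.1}$$
For $D=F$ this is [C2, Théorème 8.5.1]. Here is the verification for any $D$.

By [A5, §§3–6], the weight for $(M,0)$ at $U\in\mathfrak n_P\cap\mathfrak o$ is obtained as follows. Take a regular element $t=(t_i)$ of the centre of $\mathfrak m$, and form the orthogonal set attached to the semisimple element $t+U$. Correct each edge of type $\{a,b\}$ by the multiple of $\log|t_a-t_b|$ that makes it converge, and let $t\to0$.

The flags of eigenspaces of $t+U$ converge to the flags of Lemma 4.3.1 for $U$, because every limit point is lowered by $U$. Suppose $m_a\ge m_b$. On the subquotient belonging to an edge, $t+U$ is conjugate under the compact subgroup to $\begin{pmatrix}t_a&U'\\0&t_b\end{pmatrix}$. We may arrange that $U'$ converges to the corresponding block of $U$. The edge equals
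$$\log N\binom{U'}{(t_b-t_a)1_{m_b}}-n_b\log|t_a-t_b|.$$
By Lemma 4.4.1, the corrected edge tends to $e_{A;ab}(\omega(U))$. This proves (7.1.1) for $L_\pi=M$. The general case follows from the descent formulas [A6, §§7–8], which have the same form for the two sides.

**Remark 7.1.1.** — We use the correction by $|t_a-t_b|$, which is the natural one on the Lie algebra. Arthur's factor $|a^\beta-a^{-\beta}|$ has twice this first-order term. This makes no difference when $S$ contains the places above $2$. In general, it shifts the $w^S_B$ with $|B|=2$ by multiples of $\log|2|_S$.

**7.2. Arthur's expansion.** — For a nonempty $B\subset I$ put
$$v_B^S=\sum_{\mathcal H}\prod_{A\in\mathcal H}w_A^S,$$
where $\mathcal H$ runs over the hypertrees on $B$. Thus $v_B^S=1$ if $|B|=1$.

**Theorem 7.2.1.** — *For every $f_S\in\mathcal S(\mathfrak g(F_S))$,*
$$J_{\mathfrak o}(f_S\otimes\mathbf 1^S)=\frac{\operatorname{vol}([M]^1)}{|W|}\sum_\pi\Big(\prod_{B\in\pi}v_B^S\Big)J_{L_\pi}(\mathfrak o_\pi,f_S),\tag{7.2.1}$$
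*where $\pi$ runs over the partitions of $I$. Arthur's coefficients are*
$$a^{L_\pi}(S,\mathfrak o_\pi)=\operatorname{vol}([M]^1)\prod_{B\in\pi}\frac{v_B^S}{|W_B|}.$$

**Proof.** — Let $p$ be a polynomial in a set function on $B$, invariant under addition of modular functions. Restrict it to $\overline\Omega_B$ and put $E_B[p]=[p(\partial)R^S_B](0)$.

By Lemma 5.3.2, the forms $E_B$ are multiplicative in the sense of §8.1, and $E_B[e^{s\delta_B}]=h_B(s)$. Proposition 8.1.1 and Lemma 8.2.1 below give
$$E_B[\mathcal V_B(-\omega)]=v_B^S.\tag{7.2.2}$$

Consider the $(G,M)$-families
$$c_\sigma(\lambda)=R^S(\xi_\sigma(\lambda)),\qquad d_\sigma(\lambda)=Z_S(f_S,\xi_\sigma(\lambda)).$$
By Theorem 6.1.1 and Proposition 5.3.1, we have $J_{\mathfrak o}(f)=|W|^{-1}\operatorname{vol}([M]^1)\,(cd)_M$.

Let $Q\in\mathcal P(L_\pi)$ correspond to an ordering $B_1,\dots,B_p$ of $\pi$, and let $A_j$ be as in Lemma 4.4.1. Then
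$$c_M^Q=E_I\Big[\prod_j\mathcal V_{B_j}\big(-(\omega/A_j)|B_j\big)\Big]=\prod_{B\in\pi}v_B^S.$$
This does not depend on $Q$. Under that condition, [A2, Corollary 6.5] states that $(cd)_M=\sum_{L\supset M}c_M^Ld_L$. By (7.1.1), we have $d_{L_\pi}=J_{L_\pi}(\mathfrak o_\pi,f_S)$. This proves (7.2.1).

Arthur's expansion [A3, Corollary 8.4] reads
$$J_{\mathfrak o}(f_S\otimes\mathbf 1^S)=\sum_{(L,\mathfrak o')}\frac{|W_0^L|}{|W_0^G|}\,a^L(S,\mathfrak o')\,J_L(\mathfrak o',f_S).$$
Here $L$ is semi-standard, $\mathfrak o'$ induces $\mathfrak o$, and $W_0^L$ is the Weyl group of $L$.

Each pair $(L,\mathfrak o')$ is conjugate to some $(L_\pi,\mathfrak o_\pi)$, with $\pi$ unique up to $W$. Let $\operatorname{Aut}\pi$ be the group of permutations of the blocks $B\in\pi$ that preserve the multisets $(m_i)_{i\in B}$. The conjugates of $(L_\pi,\mathfrak o_\pi)$ carry total weight $|\operatorname{Aut}\pi|^{-1}$. The $W$-orbit of $\pi$ has $|W|/(|\operatorname{Aut}\pi|\prod_B|W_B|)$ elements. So the expansion becomes
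$$\sum_\pi\frac{\prod_{B\in\pi}|W_B|}{|W|}\,a^{L_\pi}(S,\mathfrak o_\pi)\,J_{L_\pi}(\mathfrak o_\pi,f_S).$$

The coefficients are multiplicative over direct products of groups. By induction on $r$, the terms with $\pi\neq\{I\}$ agree with those of (7.2.1). Since $J_G(\mathfrak o,\cdot)\ne0$, the remaining coefficients agree too. $\square$

**7.3. Arbitrary conjugacy classes.** — Let $\gamma=\gamma_su$ be a Jordan decomposition in $G(F)$. By [A4, (8.1)], the coefficient $a^G(S,\gamma)$ vanishes unless $E=F[\gamma_s]$ is a field. In that case it equals $a^{G_{\gamma_s}}(S,u)$.

The group $G_{\gamma_s}$ is then the restriction of scalars of some $GL_{m'}(D')$, where $D'$ is Brauer equivalent to $D\otimes_FE$. So Theorem 7.2.1 over $E$, for the places above $S$, gives $a^G(S,\gamma)$ in terms of $\zeta_E$.

**7.4. Bounds.** — Let $\operatorname{disc}F$ be the absolute discriminant of $F$, and let $S_{\rm fin}$ be the set of finite places in $S$.

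**Corollary 7.4.1.** — *For every $\epsilon>0$,*
$$\frac{|a^G(S,\mathfrak o)|}{\operatorname{vol}([M]^1)}\ll_{n,[F:\mathbb Q],\epsilon}(\operatorname{disc}F)^\epsilon\sum_{\substack{s_v\ge0\ (v\in S_{\rm fin})\\ \sum s_v\le r-k}}\ \prod_{v\in S_{\rm fin}}\left|\frac{\zeta_v^{(s_v)}(1)}{\zeta_v(1)}\right|.$$

For $D=F$, this is the bound for the quotient conjectured in [M, §1], with $r-k$ in place of the semisimple rank $n-1$. The proof applies equally to Levi subgroups. The constant is ineffective when $k<r$.

**Proof.** — For $j\ge2$, the numbers $\beta_p^S(j)$ are bounded in terms of $p$ and $[F:\mathbb Q]$.

The value $j=1$ occurs in $w_B^S$ only when $B$ lies within a class. In a hypertree, the sets $B$ contained in a class $C$ satisfy $\sum(|B|-1)\le|C|-1$. So each monomial involves the $\beta^S_p(1)$ with total order at most $r-k$.

Put $\zeta_S=\prod_{v\in S_{\rm fin}}\zeta_v$ and $\kappa_p=(-1)^p(\log\zeta_S)^{(p)}(1)$, which is nonnegative. The Taylor coefficients of $(s-1)\zeta_F(s)$ at $1$ are $\ll(\operatorname{disc}F)^\epsilon$, by the convexity bound [M, §3]. In fixed degree, the residue is $\gg(\operatorname{disc}F)^{-\epsilon}$ [B]. Hence
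$$|\beta_p^S(1)|\le\kappa_p+O((\operatorname{disc}F)^\epsilon).$$

Finally, $|\zeta_S^{(p)}(1)|/\zeta_S(1)$ is the sum of $\prod_A\kappa_{|A|}$ over the partitions of a set of size $p$. It therefore dominates every product of the $\kappa$'s of total order $p$. Leibniz's rule completes the proof. $\square$

**7.5. The unit function.** — Let $D=F$. At each archimedean place, let $\mathbf 1_v$ be the product over the matrix entries of $e^{-\pi x^2}$ or $e^{-2\pi x\bar x}$. Let $\widehat\zeta$ be the product of $\zeta_F$ with its gamma factors. For $t\in\mathbb A^\times$ put $f_t(Y)=\prod_v\mathbf 1_v(t_v^{-1}Y_v)$. Define $\widehat h_B$ like $h_B$, with $|t|^s\widehat\zeta(s)$ in place of $\zeta^S(s)$.

**Corollary 7.5.1.** — *For every nilpotent orbit $\mathfrak o$,*
$$J_{\mathfrak o}(f_t)=\frac{\operatorname{vol}([M]^1)}{|W|}\,(f_t)_P(0)\,\lim_{s\to0}s^{1-r}\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{B\in\pi}\widehat h_B(s).$$

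**Proof.** — Normalize each local measure $f_{t,v}\,dY$ to have mass $1$. The proofs of Lemma 5.2.1 (1) and (2) use only three facts: independence of the entries, invariance under the compact subgroup, and (5.2.1). These hold at every place, with an extra factor $|t_v|^x$ in (5.2.1) and with gamma factors at infinity.

So $R_{f_t}/R_{f_t}(0)$ satisfies Lemma 5.3.2 with $\widehat h$ in place of $h$. Apply Theorem 6.1.1 and Proposition 8.1.1. $\square$

This is a formula of the kind conjectured at the end of [C3]; we have not matched the normalizations of the two statements.

The same argument shows that, for $D=F$, formula (7.2.1) holds when $S$ omits archimedean places, as in [C1, §6]. One then includes their gamma factors in $\zeta^S$.

## 8. A result on volumes and cumulants

**8.1.** — Let $I$ be any finite set. Families $(h_B)_{B\subset I}$ with $h_\emptyset=1$ and values in a commutative ring form an abelian group under
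$$(h*h')_B=\sum_{A\subset B}h_Ah'_{B\setminus A}.$$
The logarithm for this product is the *cumulant*
$$\kappa_B(h)=\sum_{\pi}(-1)^{|\pi|-1}(|\pi|-1)!\prod_{A\in\pi}h_A,$$
where $\pi$ runs over the partitions of $B$. Thus $\kappa(h*h')=\kappa(h)+\kappa(h')$. For any $i_0\in B$ we have
$$h_B=\sum_{i_0\in A\subset B}\kappa_A(h)\,h_{B\setminus A},\tag{8.1.1}$$
and these relations determine the cumulants.

Let $\mathcal R_B$ be the ring of complex polynomials in a set function on $B$ that are invariant under addition of modular functions. Linear forms $E_B:\mathcal R_B\to\mathbb C$ with $E_B[1]=1$ are called *multiplicative* if, for all $A\subset B$,
$$E_B[p_1(\omega|A)\,p_2(\omega/A)]=E_A[p_1]\,E_{B\setminus A}[p_2].$$
We apply such forms coefficientwise to series in $s$.

**Proposition 8.1.1.** — *Let $(E_B)$ be multiplicative, and put $h_B(s)=E_B[e^{s\delta_B(\omega)}]$. Then*
$$\kappa_B(h)=E_B[\mathcal V_B(-\omega)]\,s^{|B|-1}+O(s^{|B|}).$$

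**Proof.** — Put $\psi=-\omega$. Assume at first that $\psi$ is submodular on $B$ and that $s>0$. We integrate $e^{s(x(B)-\psi(B))}dx$ over three subsets of $\mathbb R^B$:

- over the set $\{x_i\le\psi(\{i\})\text{ for all }i\}$, obtaining $\mathsf b_B(\psi)=s^{-|B|}e^{s\delta_B(\omega)}$;
- over the polyhedron $\{x\le\psi\}$, obtaining $\mathsf p_B(\psi)$;
- over the part of the first set where $A\mapsto x(A)-\psi(A)$ is maximal at $A=B$, obtaining $\mathsf c_B(\psi)$.

The third set is bounded, since $x_i\ge\psi(B)-\psi(B\setminus\{i\})$ on it. Hence $\mathsf c_B(\psi)$ is an entire function of $s$.

Fix $i_0\in B$. Increase the coordinate $x_{i_0}$ of a point of the polyhedron until it meets a face $x(A)=\psi(A)$ with $i_0\in A$. For almost every point, this $A$ is unique. By submodularity, the face is the product of $\Pi(\psi|A)$ and the polyhedron of $\psi/A$. Therefore
$$\mathsf p_B(\psi)=s^{-1}\sum_{i_0\in A\subset B}\mathcal V_A(\psi|A)\,\mathsf p_{B\setminus A}(\psi/A).\tag{8.1.2}$$

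Next, for almost every $x$ in the first set, the supermodular function $x-\psi$ has a unique maximizer $A$. A set maximizes a supermodular function as soon as it does so among its subsets and among its supersets.

The condition on supersets says that $x|(B\setminus A)\le\psi/A$. By submodularity, it implies $x_i\le\psi(\{i\})$ for $i\notin A$. The condition on subsets, together with the remaining inequalities, says that $x|A$ lies in the third set for $\psi|A$. Therefore
$$\mathsf b_B(\psi)=\sum_{A\subset B}\mathsf c_A(\psi|A)\,\mathsf p_{B\setminus A}(\psi/A).\tag{8.1.3}$$

By induction, (8.1.2) and (8.1.3) show that $\mathsf p_B$ and $\mathsf c_B$ are Laurent series in $s$ with coefficients in $\mathcal R_B$. The submodular functions have nonempty interior. So both identities hold for all $\psi$, and the polar part of $\mathsf c_B$ vanishes identically.

Now apply the forms $E_B$. By (8.1.1) and (8.1.2), we have $\kappa_B(E\mathsf p)=s^{-1}E_B[\mathcal V_B(\psi)]$. By (8.1.3), we have $E\mathsf b=E\mathsf c*E\mathsf p$. Taking cumulants gives
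$$s^{-|B|}\kappa_B(h)=\kappa_B(E\mathsf c)+s^{-1}E_B[\mathcal V_B(\psi)].$$
The first term on the right is a power series in $s$. $\square$

**8.2. Hook products.** — We return to the functions $h_B$ of §5.3.

**Lemma 8.2.1.** — *We have $\kappa_B(h)=v_B^S\,s^{|B|-1}+O(s^{|B|})$.*

**Proof.** — Put $g_A=\sum_{C\subset A}(-1)^{|A\setminus C|}\log h_C$. Then $\log h_B=\sum_{A\subset B}g_A$, and $g_A=0$ for $|A|\le1$. We have
$$\log h_C=\sum_{i\in C}\ \sum_{c\le n_i}\log z_{n_i-c}\big(s\cdot\#\{j\in C:j>i,\ n_j\ge c\}\big).$$

Let $|A|\ge2$. The term $(i,c)$ cancels in $g_A$ unless it depends on the membership in $C$ of every element of $A$. This requires $i=\min A$ and $c\le n_A^-$. In that case it contributes the finite difference of order $|A|-1$ and step $s$ of $\log z_{n_A^+-c}$ at $0$. Hence
$$g_A=w_A^S\,s^{|A|-1}+O(s^{|A|}).$$

Now expand $h_B=\prod_{A\subset B}\big(1+(e^{g_A}-1)\big)$ as a sum over hypergraphs on $B$, and decompose each hypergraph into connected components. We obtain
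$$\kappa_B(h)=\sum_{\mathcal H\text{ connected}}\ \prod_{A\in\mathcal H}(e^{g_A}-1).$$
A connected hypergraph on $B$ satisfies $\sum_{A\in\mathcal H}(|A|-1)\ge|B|-1$, with equality exactly for hypertrees. $\square$
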